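\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\hm}{hm}

\begin{document}
\title[Lattice trees and the failure of conformal invariance]{Lattice trees, lattice animals and\\ the failure of conformal invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lattice trees and lattice animals are the standard lattice models of branched polymers. Like the self-avoiding walk, they have an exact restriction property, and Schramm named planar lattice trees as a model which might be conformally invariant in the scaling limit. Physicists have argued for the opposite conclusion, on the basis of field theory and simulations, since the work of Miller and De'Bell.

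We prove that critical lattice trees, bond animals and site animals joining two boundary points of a planar domain have no conformally invariant scaling limit, even if only the outer boundary of the limit is considered. We also prove, in every dimension $d\geq 2$, that no normalization of the critical measure on unrooted polymers converges to a nonzero dilation invariant measure. Neither result assumes the existence of critical exponents.
\end{abstract}

\maketitle

\section{Introduction}

Many critical lattice models in the plane are expected to become conformally invariant as the mesh tends to zero. This is a theorem for, among others, site percolation on the triangular lattice \cite{Smi} and the uniform spanning tree \cite{LSWust}. Some models consist of a single connected object, weighted by a fugacity raised to its size. These also have an exact restriction property: conditioning the object to stay in a subdomain gives the model in that subdomain. Lawler, Schramm and Werner \cite{LSWres} showed that conformal invariance and restriction together leave only a one-parameter family of outer boundaries. This singles out SLE$_{8/3}$ as the candidate limit for the self-avoiding walk \cite{LSWsaw}. The analogous candidate for self-avoiding polygons is Werner's measure on loops \cite{Wer}.

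Lattice trees and lattice animals are the branched counterparts of the self-avoiding walk, and they have the same restriction property. They are well understood in high dimensions (see e.g.\ \cite{DerSla,FitHof}), but much less so in the plane. The number of trees or animals of size $n$, up to translation, is believed to behave like $n^{-\theta}\lambda^n$. The growth constant $\lambda$ exists \cite{Kla,Kle}, and there are bounds on the subexponential correction \cite{Jan,Mad}. Parisi and Sourlas \cite{ParSou} predicted that $\theta=1$ in two dimensions. This was proved by Brydges and Imbrie \cite{BryImb} for an exactly solvable continuum model (see also \cite{KenWin}), but their method does not apply on the lattice.

In his list of open problems, Schramm \cite[Section 2]{Sch} raised the possibility that planar lattice trees are conformally invariant, and asked about their scaling limit. The view in the physics literature is that they are not. Miller and De'Bell \cite{MilDeB} argued that the natural formulation of conformal invariance is inconsistent for the field theory of branched polymers. Hsu, Nadler and Grassberger \cite{HNG} found in simulations that the exponents of animals in wedges and cones do not depend on the angle in the way conformal invariance requires. To our knowledge, neither answer has been proved.

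In this paper we show that the answer is negative, with conformal invariance understood in the sense in which it is conjectured for the self-avoiding walk. As the physics predictions suggest, the obstruction is that large polymers are too numerous. There are two difficulties in turning this into a proof. The counting exponent is not known on the lattice. Moreover, the law of a polymer in a domain is a probability measure, so it does not directly record how many polymers there are. We resolve the first difficulty by cutting polymers in two, and the second by observing one polymer from two very different scales.

Our results concern polymers weighted by the critical fugacity. They do not decide whether a scaling limit without conformal invariance exists, a question which Schramm posed for trees of a fixed size. They also leave open weaker forms of symmetry, such as invariance up to a Radon--Nikodym factor, or invariance of the backbone alone.

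\section{Definitions and main result}\label{sec:def}

Let $d\geq 2$. A \emph{bond animal} is a finite connected subgraph of the nearest neighbor lattice $\Z^d$, and a \emph{lattice tree} is a bond animal without cycles. For both, the size $|T|$ is the number of edges. A \emph{site animal} is a finite connected induced subgraph, and its size is the number of vertices. We fix one of these three models and call its elements \emph{polymers}. A polymer is also viewed as a compact set, the union of its vertices and edges.

Let $t_n$ be the number of translation classes of polymers of size $n$. This sequence grows at most exponentially, and concatenation gives $t_nt_m\leq t_{n+m}$ (see \cite{Kla,Kle}). Hence
\begin{equation}\label{eq:zc}
z_c:=\lim_{n\to\infty}t_n^{-1/n}\in(0,\infty)\qquad\text{and}\qquad t_nz_c^n\leq 1\quad\text{for all }n\geq 1 .
\end{equation}
The \emph{weight} of a polymer $T$, and of any rescaled copy of it, is $z_c^{|T|}$. For $k\geq0$ we set
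\[
m_k(z)=\sum_{T:\ 2^k\leq\diam T<2^{k+1}}z^{|T|},\qquad M_k=2^{dk}m_k(z_c),
\]
where the sum is over translation classes. Up to constants, $M_k$ is the total weight of the polymers of diameter about $2^k$ in a box of comparable size.

Now let $d=2$. The \emph{hull} of a compact set $X\subset\C$, denoted by $\Hull X$, is the complement of the unbounded component of $\C\setminus X$. Its boundary is the \emph{outer boundary} of $X$. Compact sets are always equipped with the Hausdorff distance.

A \emph{marked polygon} $(D,a,b)$ consists of the interior $D$ of a simple closed polygon and two distinct points $a,b\in\partial D$ which are not corners. If $a,b\in\delta\Z^2$, let $Z_\delta(D,a,b)$ be the total weight of the polymers on $\delta\Z^2$ which are contained in $\overline D$ and contain $a$ and $b$. Normalizing these weights gives a probability measure $P_\delta^{D,a,b}$. We write $Z_\delta(D)$ when the marked points are clear.

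A \emph{lattice approximation} of $(D,a,b)$ consists of meshes $\delta_j\to0$ and marked polygons $(D_j,a_j,b_j)$ with $a_j,b_j\in\delta_j\Z^2$, whose corners and marked points converge to those of $(D,a,b)$. The measures $P_{\delta_j}^{D_j,a_j,b_j}$ are well defined for large $j$, and by compactness they have subsequential weak limits.

\begin{definition}\label{def:ci}
The model has a \emph{conformally invariant scaling limit} if there are laws $\PP^{D,a,b}$ on compact subsets of $\overline D$, indexed by marked polygons, with the following properties.
\begin{itemize}
\item[(a)] If $X$ is a subsequential limit in law of the polymers along a lattice approximation of $(D,a,b)$, then $\Hull X$ has law $\PP^{D,a,b}$.
\item[(b)] Every conformal map from $D$ onto $\tilde D$ taking $a,b$ to $\tilde a,\tilde b$ maps $\PP^{D,a,b}$ to $\PP^{\tilde D,\tilde a,\tilde b}$.
\end{itemize}
\end{definition}

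Conformal maps between polygons extend to homeomorphisms of the closures and commute with taking hulls. Thus Definition \ref{def:ci} asks for less than convergence of the polymers themselves to a conformally invariant family of random sets. Our main result is that even this fails.

\begin{theorem}\label{thm:main}
Critical lattice trees, bond animals and site animals on $\Z^2$ do not have a conformally invariant scaling limit.
\end{theorem}

In particular, the limit is not chordal SLE$_\kappa$ for any $\kappa$, and its hull is not given by any of the restriction measures of \cite{LSWres}.

For self-avoiding polygons, conformal invariance is usually formulated for an infinite measure without marked points. The analogue for polymers is the measure $\mu_\delta$ which gives each polymer on $\delta\Z^d$ its weight. We restrict it to the locally compact space of compact subsets of $\R^d$ with positive diameter.

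\begin{theorem}\label{thm:unrooted}
Let $d\geq2$. For each of the three models, there are no constants $c_\delta>0$ such that, as $\delta\to0$, $c_\delta\mu_\delta$ converges vaguely to a nonzero Radon measure which is invariant under the dilation $x\mapsto2x$.
\end{theorem}

The proof of Theorem \ref{thm:main} has three steps, and it only uses meshes which are powers of $2$. Section \ref{sec:prelim} collects the tools that they share.

First, in Section \ref{sec:weight}, we show that $M_k+M_{k+1}\geq c2^k$ for all $k$. This is the only step which uses that a polymer can be cut into two polymers.

Second, in Section \ref{sec:boundary}, we assume that a conformally invariant limit exists and show that it touches the boundary only at the marked points. This lets us pass the restriction property to the limit, and it determines the asymptotic ratios of partition functions in nested polygons.

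Third, in Section \ref{sec:scales}, we show that these ratios force $M_k$ to grow more slowly than any exponential in $k$. The steps are combined in Section \ref{sec:proof}, where we also prove Theorem \ref{thm:unrooted}.

\section{Preliminary results}\label{sec:prelim}

In this section $d=2$. Throughout the paper, $c$ and $C$ denote positive constants which may change from line to line. They never depend on the mesh, on the marked points or on the parameter $\eps$ of Section \ref{sec:scales}.

We rotate the coordinates $w=x+iy$ so that the lattice becomes $\Lambda=e^{i\vartheta}\Z^2$, with $\tan\vartheta$ irrational. This does not affect Definition \ref{def:ci}. Its purpose is that each of the functions $y$, $x+y$ and $x-y$ is injective on $\Lambda$.

A \emph{subpolygon} of $(D,a,b)$ is a marked polygon $(D',a,b)$ such that $D'\subsetneq D$ and $D'$ coincides with $D$ near $a$ and $b$. We then write $A=\overline{D\setminus D'}$. Lattice approximations $(D_j,a_j,b_j)$ and $(D'_j,a_j,b_j)$ of the two polygons, with the same meshes, are \emph{compatible} if $D'_j\subset D_j$ and $\overline{D_j\setminus D'_j}\to A$. Such approximations always exist: apply to both polygons a similarity which is close to the identity and maps $a,b$ to lattice points.

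Let $G_D$ be the Green function of $D$. The Poisson kernel $h_D(w,b)$ is its inward normal derivative at $b$, and $H_D(a,b)$ is the inward normal derivative of $h_D(\cdot,b)$ at $a$. All three increase with the domain. If $D'$ is a subpolygon and $\hm$ denotes harmonic measure, then
\begin{equation}\label{eq:diff}
h_D(w,b)-h_{D'}(w,b)=\int_{\partial D'\cap D}h_D(\xi,b)\,\hm_{D'}(w,d\xi),\qquad w\in D',
\end{equation}
because the left-hand side is bounded and harmonic in $D'$.

Let $\HH$ be the upper half-plane. Let $\mathcal Q^*$ be the family of bounded sets $B=\overline{B\cap\HH}$ such that $0\notin B$ and $\HH\setminus B$ is simply connected. For $B\in\mathcal Q^*$, let $\Phi_B$ map $\HH\setminus B$ conformally onto $\HH$, with $\Phi_B(0)=0$ and $\Phi_B(w)/w\to1$ at infinity. Suppose that a conformal map from $(D,a,b)$ onto $(\HH,0,\infty)$ sends $D'$ to $\HH\setminus B$. Then conformal invariance of the Green function gives
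\begin{equation}\label{eq:phi}
\Phi_B'(0)=H_{D'}(a,b)/H_D(a,b).
\end{equation}
We will use the following theorem. It is Proposition 3.3 of \cite{LSWres}, in the form given by the last remark of Section 3 of that paper.

\begin{theorem}[Lawler, Schramm, Werner]\label{thm:lsw}
Let $K$ be a random nonempty relatively closed subset of $\HH$ such that $\overline K\cap\R\subset\{0\}$ and $\C\setminus\overline K$ is connected. Suppose that the law $\PP$ of $K$ is invariant under dilations. Suppose also that, for all $B\in\mathcal Q^*$ with $\PP(K\cap B=\emptyset)>0$, the conditional law of $\Phi_B(K)$ given $K\cap B=\emptyset$ is $\PP$. Then there exists $\alpha>0$ such that $\PP(K\cap B=\emptyset)=\Phi_B'(0)^\alpha$ for all $B\in\mathcal Q^*$.
\end{theorem}

The next lemma records the part of the restriction property which passes to the limit without any information on the behavior at the boundary.

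\begin{lemma}\label{lem:limit}
Suppose that the laws $\PP^{D,a,b}$ satisfy (a) of Definition \ref{def:ci}. Take compatible approximations of $(D,a,b)$ and a subpolygon $D'$, and let $p$ be a subsequential limit of $p_j=Z_{\delta_j}(D'_j)/Z_{\delta_j}(D_j)$. Then
\[
p\,\PP^{D',a,b}\leq\PP^{D,a,b},
\]
and the two sides agree on the set $\{K:K\cap A=\emptyset\}$.
\end{lemma}

\begin{proof}
Let $P_j$ and $P'_j$ be the polymer laws in $D_j$ and $D'_j$. Then $p_jP'_j$ is the restriction of $P_j$ to $\{T\subset\overline{D'_j}\}$. Along a further subsequence, $P_j\to P$ and $P'_j\to P'$, and therefore $pP'\leq P$.

Let $\varphi$ be a continuous function which vanishes on all sets within some positive distance of $A$. For large $j$, a polymer $T\subset\overline{D_j}$ with $\varphi(T)\neq0$ avoids $\overline{D_j\setminus D'_j}$, so it lies in $\overline{D'_j}$. Hence $P_j(\varphi)=p_jP'_j(\varphi)$, and so $pP'=P$ on the open set $\{X:X\cap A=\emptyset\}$.

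If $X\subset\overline D$ avoids $A$, then $X\subset\overline{D'}$. The bounded components of $\C\setminus X$ then lie in $D'$, so $\Hull X$ avoids $A$ as well. Thus the event $\{X\cap A=\emptyset\}$ depends only on the hull, and the lemma follows by taking hulls.
\end{proof}

We will apply limit statements to families of polygons indexed by a compact set $\KK$ of pairs $(a,b)$. In each family, the corners and the set $A$ depend continuously on $(a,b)$. Let $\KK_\delta$ be the set of pairs in $\KK$ with both points in $\delta\Lambda$. Any sequence $(a_j,b_j)\in\KK_{\delta_j}$ with $\delta_j\to0$ has a subsequence which yields compatible approximations. So a strict inequality between limits of ratios of partition functions, if valid for every pair in $\KK$, holds for the ratios themselves for all small $\delta$ and all pairs in $\KK_\delta$. We refer to this as \emph{uniformity}.

The first such family consists of rectangles. From now on
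\[
\KK=\big\{(a,b):a\in[1,6]\times[\tfrac15,2],\ b\in[3,4]\times[-\tfrac3{10},-\tfrac15]\big\},
\]
and for $(a,b)\in\KK$ and $L\geq7$ we put
\[
Q_L=Q_L(a,b)=(0,L)\times(\operatorname{Im}b,\operatorname{Im}a).
\]

\begin{lemma}\label{lem:count}
Let $\delta=2^{-k}$, with $k$ sufficiently large.
\begin{itemize}
\item[(i)] We have $M_k\leq C\sum_{(a,b)\in\KK_\delta}Z_\delta(Q_7,a,b)$.
\item[(ii)] Let $0\leq i\leq3$. The total weight of the polymers on $\delta\Lambda$ which lie in $[-20,20]^2$ and have diameter in $[2^i,16)$ is at most $C(M_{k+i}+\dots+M_{k+3})$.
\end{itemize}
\end{lemma}

\begin{proof}
A polymer on $\delta\Lambda$ with diameter in $[1,2)$ has height or width at least $1/2$. Since $\Lambda$ is invariant under rotation by $\pi/2$, the translation classes with height at least $1/2$ have total weight at least $m_k(z_c)/2$. Each of these has at least $c\delta^{-2}$ translates whose lowest vertex $b$ lies in $[3,4]\times[-\frac3{10},-\frac15]$. If $a$ is the highest vertex of such a translate, then $(a,b)\in\KK_\delta$ and the translate is counted in $Z_\delta(Q_7,a,b)$. This proves (i).

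Part (ii) holds because each class has at most $C\delta^{-2}$ translates in $[-20,20]^2$.
\end{proof}

Note that a polymer has a unique highest and a unique lowest vertex. It therefore contributes to at most one term of the sum in (i). The same is true if $Q_7$ is replaced by any polygon lying between the horizontal lines through $a$ and $b$.

\section{The weight of large polymers}\label{sec:weight}

In this section $d\geq2$ is arbitrary, and we prove the following estimate.

\begin{theorem}\label{thm:weight}
For all $k\geq0$ we have $M_k+M_{k+1}\geq c\,2^k$ and $M_k\leq C\,2^{2dk}$.
\end{theorem}

It may help to translate this into exponents, although we do not use them. Suppose that $t_nz_c^n\approx n^{-\theta}$ and that polymers of size $n$ have diameter about $n^\nu$. Then the lower bound says that $\theta\leq1+(d-1)\nu$. A dilation invariant limit would require $\theta=1+d\nu$, and the prediction of \cite{ParSou} is $\theta=1+(d-2)\nu$.

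Cutting a tree in two was used in \cite{Jan} to bound $t_n$ from below. We sort the pieces by diameter instead of size, and we use all cuts along a path. The resulting inequality serves as a finite-size criterion, in the spirit of \cite{Sim}.

\begin{lemma}\label{lem:cut}
For all $z\geq0$ and $k\geq2$,
\[
m_k(z)\leq4\cdot5^d\,2^{(d-1)k}\big(m_{k-2}(z)+m_{k-1}(z)+m_k(z)\big)^2 .
\]
\end{lemma}

\begin{proof}
Let $R=2^k$, and let $T$ represent a class with $R\leq\diam T<2R$. Choose a self-avoiding path $\omega_0,\dots,\omega_n$ in $T$ with $|\omega_n-\omega_0|\geq R$, and a spanning tree of $T$ which contains this path. Removing the edge $\omega_j\omega_{j+1}$ from the spanning tree splits the vertices of $T$ into two connected sets $S_j\ni\omega_0$ and $S_j^c\ni\omega_n$.

For site animals, let $T_1$ and $T_2$ be the subgraphs induced by $S_j$ and $S_j^c$. For trees and bond animals, let $T_1$ consist of $S_j$ and the edges of $T$ with both endpoints in $S_j$, and let $T_2$ consist of the other edges of $T$ and their endpoints. Every edge of $T_2$ then has an endpoint in $S_j^c$, so $T_2$ is connected. In all three cases $T_1$ and $T_2$ are polymers of the same model, $|T|=|T_1|+|T_2|$, and the pair $(T_1,T_2)$ determines $T$. Different values of $j$ give different pairs.

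The distance $|\omega_j-\omega_0|$ changes by at most $1$ at each step, so it lies in $[R/4,R/2)$ for at least $R/4$ values of $j$. For these, $|\omega_n-\omega_{j+1}|\geq R/2-1\geq R/4$. Both pieces therefore have diameter in $[R/4,2R)$.

Given the position of $T_1$ and the class of $T_2$, there are at most $(4R+1)^d\leq(5R)^d$ possible positions for $T_2$. Summing over $T$ and $j$, we obtain
\[
\frac R4\,m_k(z)\leq(5R)^d\big(m_{k-2}(z)+m_{k-1}(z)+m_k(z)\big)^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weight}]
A polymer of diameter less than $2^{k+1}$ has size at most $C2^{dk}$. By \eqref{eq:zc}, $m_k(z_c)\leq C2^{dk}$, which is the upper bound.

Put $g_k(z)=2^{(d-1)k}m_k(z)$, so that $M_k=2^kg_k(z_c)$. Each $g_k$ is a polynomial with nonnegative coefficients, and $g_k(0)=0$. By Lemma \ref{lem:cut}, there is a constant $C_0$, depending only on $d$, such that
\begin{equation}\label{eq:quad}
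g_k\leq C_0(g_{k-2}+g_{k-1}+g_k)^2,\qquad k\geq2 .
\end{equation}
Let $\eta=1/(10C_0)$, and suppose that $g_{k_0}(z_c)<\eta$ and $g_{k_0+1}(z_c)<\eta$ for some $k_0$. Then there is $z_1>z_c$ such that $g_{k_0}<\eta$ and $g_{k_0+1}<\eta$ on $[0,z_1]$.

If $g_{k-2}<\eta$ and $g_{k-1}<\eta$ on $[0,z_1]$, then $g_k$ does not take the value $\eta$ on this interval, since \eqref{eq:quad} would give $\eta\leq9C_0\eta^2<\eta$. By continuity, $g_k<\eta$ on $[0,z_1]$. Induction now gives $m_k(z_1)\leq\eta2^{-(d-1)k}$ for all $k\geq k_0$, and hence $\sum_nt_nz_1^n<\infty$. This contradicts $z_1>z_c$. Thus $\max\{g_k(z_c),g_{k+1}(z_c)\}\geq\eta$ for every $k$, which is the lower bound.
\end{proof}

\section{Contact with the boundary}\label{sec:boundary}

In this section $d=2$, and we assume that the model has a conformally invariant scaling limit. Our goal is the following consequence of this assumption.

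\begin{proposition}\label{prop:ratio}
There exists $\alpha>0$ such that, for every marked polygon $(D,a,b)$, every subpolygon $D'$ and all compatible approximations,
\begin{equation}\label{eq:ratio}
\lim_{j\to\infty}\frac{Z_{\delta_j}(D'_j)}{Z_{\delta_j}(D_j)}=\bigg(\frac{H_{D'}(a,b)}{H_D(a,b)}\bigg)^{\alpha}.
\end{equation}
\end{proposition}

By (b) of Definition \ref{def:ci}, there is a dilation invariant law $\PP$ on compact subsets of $\overline\HH\cup\{\infty\}$ whose image under any conformal map from $(\HH,0,\infty)$ onto $(D,a,b)$ is $\PP^{D,a,b}$. We write $K$ for a sample from any of these laws. It is connected and contains the marked points. The lattice model is symmetric in $a$ and $b$, so $\PP$ is also invariant under $w\mapsto-1/w$.

Theorem \ref{thm:lsw} applies only to sets which do not touch the boundary. We first use criticality to show that $K$ does not cover the boundary, and then deduce that it does not touch it.

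\begin{lemma}\label{lem:nofill}
We have $\PP\big(K\supset(0,\infty)\big)<1$.
\end{lemma}

\begin{proof}
Suppose not. By the symmetry $w\mapsto-1/w$, we then have $K\supset\partial D$ almost surely in every marked polygon. Apply Lemma \ref{lem:limit} to $D=Q_{14}$ and $D'=Q_7$. The laws $\PP^{D,a,b}$ and $\PP^{D',a,b}$ are mutually singular, so $p=0$. By uniformity, there are numbers $\rho_k\to0$ such that, for $\delta=2^{-k}$ with $k$ large,
\[
Z_\delta(Q_7)\leq\rho_k\big(Z_\delta(Q_{14})-Z_\delta(Q_7)\big)\qquad\text{for all }(a,b)\in\KK_\delta .
\]
A polymer counted on the right contains $b$ and a point with $x>7$, so its diameter lies in $[2,16)$. It is counted for only one pair $(a,b)$. Summing over $\KK_\delta$ and using Lemma \ref{lem:count}, we get
\[
M_k\leq C\rho_k(M_{k+1}+M_{k+2}+M_{k+3}).
\]
So, for every large $k$, one of $M_{k+1},M_{k+2},M_{k+3}$ is at least $2^{13}M_k$. Starting from a large $k_0$, we find indices $k_n\leq k_0+3n$ with $M_{k_n}\geq2^{13n}M_{k_0}$. Since $M_{k_0}>0$, this contradicts the bound $M_k\leq C2^{4k}$ of Theorem \ref{thm:weight}.
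\end{proof}

\begin{lemma}\label{lem:notouch}
Almost surely under $\PP$, we have $K\cap\R=\{0\}$.
\end{lemma}

\begin{proof}
Let $(D,a,b)$ be a marked square with sides parallel to the axes. By Lemma \ref{lem:nofill}, and since $K$ is closed, there is a point $w_0\in\partial D$, other than a corner or a marked point, which $K$ misses with positive probability. Let $\zeta(K)$ be the distance from $w_0$ to $K$ in the supremum norm. Choose a small $s>0$ with
\[
\PP^{D,a,b}(\zeta>s)>0\qquad\text{and}\qquad\PP^{D,a,b}(\zeta=s)=0 .
\]
Let $D'$ be obtained from $D$ by removing the closed square with center $w_0$ and side length $2s$, and apply Lemma \ref{lem:limit}. Here $\{K\cap A=\emptyset\}=\{\zeta>s\}$, so the equality in that lemma shows that $p>0$. The inequality then gives $\PP^{D',a,b}(\zeta=s)=0$.

Under $\PP^{D',a,b}$ we always have $\zeta\geq s$. Hence $\zeta>s$ almost surely, so $K$ avoids the three sides of the notch. Mapping $D'$ to $\HH$, we obtain a nontrivial interval in $\R\setminus\{0\}$ which $K$ almost surely avoids. Countably many images of this interval under dilations and $w\mapsto-1/w$ cover $\R\setminus\{0\}$.
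\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ratio}]
Let $D'$ be a subpolygon of $(D,a,b)$. By Lemma \ref{lem:notouch}, $K\subset D'\cup\{a,b\}$ almost surely under $\PP^{D',a,b}$, and in particular $K\cap A=\emptyset$. Lemma \ref{lem:limit} therefore shows that every subsequential limit of the ratio in \eqref{eq:ratio} equals
\begin{equation}\label{eq:p}
p=\PP^{D,a,b}\big(K\subset D'\cup\{a,b\}\big),
\end{equation}
and that
\begin{equation}\label{eq:restr}
\PP^{D,a,b}\big(\,\cdot\,\cap\{K\subset D'\cup\{a,b\}\}\big)=p\,\PP^{D',a,b}.
\end{equation}

We extend \eqref{eq:restr} to general subdomains. Let $B\in\mathcal Q^*$, let $f$ map $(\HH,0,\infty)$ conformally onto $(D,a,b)$, and put $U=f(\HH\setminus B)$ and $f_U=f\circ\Phi_B^{-1}$. The domain $U$ is simply connected and coincides with $D$ near $a$ and $b$. We can therefore choose subpolygons $D^1\subset D^2\subset\cdots$ of $D$ with union $U$. Since $K$ is compact, the events $\{K\subset D^n\cup\{a,b\}\}$ increase to $\{K\subset U\cup\{a,b\}\}$.

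Let $f_n$ map $(\HH,0,\infty)$ conformally onto $(D^n,a,b)$, with $|f_n'(0)|=|f_U'(0)|$. By Carath\'eodory's kernel theorem and Schwarz reflection, $f_n\to f_U$ uniformly on compact subsets of $\HH$ and near $0$ and $\infty$. By Lemma \ref{lem:notouch}, $f_n(K)\to f_U(K)$ almost surely under $\PP$. Letting $n\to\infty$ in \eqref{eq:restr}, we see that the restriction of $\PP^{D,a,b}$ to $\{K\subset U\cup\{a,b\}\}$ is a constant multiple of the image of $\PP$ under $f_U$. This is the conditional invariance required in Theorem \ref{thm:lsw}.

The set $K\cap\HH$ is nonempty, and its closure in $\C$ meets $\R$ only at $0$. Since $K$ is the image of a hull, every component of $\HH\setminus K$ is adjacent to $\R\setminus\{0\}$. The complement in $\C$ of the closure of $K\cap\HH$ is thus connected. So Theorem \ref{thm:lsw} applies, and \eqref{eq:ratio} follows from \eqref{eq:phi} and \eqref{eq:p}.
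\end{proof}

\section{Comparison of two scales}\label{sec:scales}

We now show that \eqref{eq:ratio} controls the growth of $M_k$.

\begin{proposition}\label{prop:scales}
Let $d=2$, and suppose that the conclusion of Proposition \ref{prop:ratio} holds. Then there is a constant $C_1$ such that, for every integer $\ell\geq5$ and all $k$ sufficiently large depending on $\ell$,
\[
M_k\leq C_1(M_{k-\ell}+M_{k-\ell+1}+M_{k-\ell+2}+M_{k-\ell+3}).
\]
\end{proposition}

What matters is that $C_1$ does not depend on $\ell$. The idea is as follows. Let $\eps=2^{-\ell}$, and attach a tube of size $\eps$ to the left side of $Q_7$. A polymer pinned at its highest and lowest vertices reaches the end of the tube with probability of order $\eps^2$. The same polymer is also pinned at two extreme vertices inside the tube. Seen from these, it has reached a distance $1/\eps$ times their separation, which again has probability of order $\eps^2$. The two factors cancel, so the total weights at the two scales are comparable. We bend the tube in order to keep the two extreme vertices apart.

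Define the tube and a slightly shorter version of it by
\begin{align*}
\Theta&=\big([-3,0]\times[0.9,1]\big)\cup\big([-3,-2.9]\times[-1,1]\big),\\
\Theta'&=\big([-3,0]\times[0.9,1]\big)\cup\big([-3,-2.9]\times[-0.9,1]\big).
\end{align*}
For $(a,b)\in\KK$, let $V_\eps$ and $V'_\eps$ be the interiors of $\overline{Q_7}\cup\eps\Theta$ and $\overline{Q_7}\cup\eps\Theta'$. Then $Q_7$ is a subpolygon of both.

For the small scale, let $\UU$ be the compact set of pairs $(u,v)$ with
\[
u\in[-3,-2.7]\times[-1,-0.7],\qquad v\in[-3,-2.7]\times[0.7,1].
\]
Given $(u,v)\in\UU$, let $s$ be the value of $x+y$ at $u$, and let $t$ be the value of $x-y$ at $v$. Both lie in $[-4,-3.4]$. Consider the triangle
\[
\Delta=\{x\leq0,\ x+y\geq s,\ x-y\geq t\}.
\]
For $L\geq5$, let $W_L=W_L(u,v)$ be the interior of $\Delta\cup([0,L]\times[-L,L])$. The points $u$ and $v$ lie on the two slanted sides of $\Delta$, at distance more than $1/2$ from all other sides. So $(W_L,u,v)$ is a marked polygon, and $W_5$ is a subpolygon of it for $L>5$.

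We need two estimates on Poisson kernels and one combinatorial inequality.

\begin{lemma}\label{lem:tube}
For $(a,b)\in\KK$ and $\eps\leq2^{-5}$,
\[
c\leq H_{Q_7}(a,b)\leq H_{V_\eps}(a,b)\leq C,\qquad H_{V_\eps}(a,b)-H_{V'_\eps}(a,b)\geq c\eps^2 .
\]
\end{lemma}

\begin{proof}
The lower bound on $H_{Q_7}$ holds by compactness of $\KK$. The upper bound follows by comparing $V_\eps$ with the horizontal strip through $a$ and $b$.

Let $w_\eps=\eps(1+i)$. The functions $h_{Q_7}(\cdot,a)$ and $h_{Q_7}(\cdot,b)$ are positive and harmonic in the half-disk $\{|w|<1/5,\ x>0\}$. They vanish on its diameter and are at least $c$ at the point $1/10$. By the boundary Harnack inequality,
\begin{equation}\label{eq:hopf}
h_{Q_7}(w_\eps,a)\geq c\eps,\qquad h_{Q_7}(w_\eps,b)\geq c\eps .
\end{equation}

Let $\Sigma=\eps([-2.97,-2.93]\times\{-0.9\})$, which is a subset of $\partial V'_\eps\cap V_\eps$. The interior of $\eps(\Theta\cup([0,2]\times[-2,2]))$ is a subdomain of $V_\eps$ whose shape does not depend on $\eps$. Harnack's inequality in this subdomain and \eqref{eq:hopf} give $h_{V_\eps}(\cdot,b)\geq c\eps$ on $\Sigma$.

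By the same scaling, with $\Theta'$ in place of $\Theta$, we have $\hm_{V'_\eps}(w,\Sigma)\geq c$ on the circle $|w-w_\eps|=\eps/2$. On this circle $G_{Q_7}(w,w_\eps)\leq C$, by comparison with the half-plane $\{x>0\}$. The maximum principle gives $\hm_{V'_\eps}(w,\Sigma)\geq c\,G_{Q_7}(w,w_\eps)$ for all $w\in Q_7$ outside the circle. For such $w$, \eqref{eq:diff} yields
\[
h_{V_\eps}(w,b)-h_{V'_\eps}(w,b)\geq c\eps\,G_{Q_7}(w,w_\eps).
\]
Taking normal derivatives at $a$ and using \eqref{eq:hopf} again completes the proof.
\end{proof}

\begin{lemma}\label{lem:far}
For $(u,v)\in\UU$ and $5\leq L<L'$,
\[
c\leq H_{W_5}(u,v)\leq H_{W_{L'}}(u,v)\leq C,\qquad H_{W_{L'}}(u,v)-H_{W_L}(u,v)\leq CL^{-2}.
\]
\end{lemma}

\begin{proof}
By compactness, $c\leq H_{W_5}(u,v)\leq C$. It is enough to prove the last inequality, since the case $L=5$ then gives the upper bound on $H_{W_{L'}}$.

All the domains lie in the half-plane $\Pi=\{x>-4\}$, and $|\xi|\geq L$ for $\xi\in\partial W_L\cap W_{L'}$. For such $\xi$, and for $w$ in the half-disk of radius $1/10$ at $v$,
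\[
G_{W_{L'}}(\xi,w)\leq G_\Pi(\xi,w)\leq C/L .
\]
The left-hand side is harmonic in $w$ and vanishes on the diameter of the half-disk. Its normal derivative at $v$, which is $h_{W_{L'}}(\xi,v)$, is therefore at most $C/L$.

Now let $w$ lie in the half-disk of radius $1/10$ at $u$. Brownian motion from $w$ reaches $\{|\xi|\geq L\}$ before leaving $\Pi$ with probability at most $C/L$. By \eqref{eq:diff}, the function $h_{W_{L'}}(\cdot,v)-h_{W_L}(\cdot,v)$ is at most $C/L^2$ in this half-disk. It is harmonic there and vanishes on the diameter, so its normal derivative at $u$ is at most $C/L^2$.
\end{proof}

\begin{lemma}\label{lem:repin}
Let $\eps\leq2^{-5}$ and $\delta'=\delta/\eps\leq1/20$. Then
\[
\sum_{(a,b)\in\KK_\delta}\big(Z_\delta(V_\eps)-Z_\delta(V'_\eps)\big)\leq\sum_{(u,v)\in\UU_{\delta'}}\big(Z_{\delta'}(W_{7/\eps})-Z_{\delta'}(W_{1/\eps})\big).
\]
\end{lemma}

\begin{proof}
Each polymer is counted at most once on the left. Let $T$ be the image of such a polymer under dilation by $1/\eps$. It is a polymer on $\delta'\Lambda$, and we show that it is counted on the right.

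The part of $T$ in $\{x<0\}$ lies in $\Theta$, and it contains a point of $\Theta\setminus\Theta'$. At this point $x+y\leq-3.8$. Since $T$ is connected and contains $b/\eps$, it also meets the segment $[-3,-2.9]\times\{0.9\}$, on which $x-y\leq-3.8$. Among the vertices of $T$ in $\{x<0\}$, let $u$ minimize $x+y$ and let $v$ minimize $x-y$. Every point of $T$ is within distance $\delta'$ of a vertex, so both minima are at most $-3.7$. As $\Theta\subset[-3,0]\times[-1,1]$, this forces $(u,v)\in\UU_{\delta'}$.

By the choice of $u$ and $v$, all vertices of $T$ in $\{x<0\}$ lie in the triangle $\Delta$. By convexity, so do the edges between them. Any other point of $T$ in $\{x<0\}$ lies in $[-\delta',0]\times[0.9,1]$, which is also contained in $\Delta$. The part of $T$ in $\{x\geq0\}$ lies in $[0,7/\eps]\times[-2/\eps,2/\eps]$. Hence $T\subset\overline{W_{7/\eps}}$. Finally, $T\not\subset\overline{W_{1/\eps}}$, because $\operatorname{Re}(b/\eps)\geq3/\eps$.
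\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:scales}]
Fix $\ell\geq5$, and let $\eps=2^{-\ell}$, $\delta=2^{-k}$ and $\delta'=2^{-(k-\ell)}$. By \eqref{eq:ratio}, along lattice approximations with limiting marked points $(a,b)\in\KK$,
\[
\frac{Z_\delta(V_\eps)-Z_\delta(V'_\eps)}{Z_\delta(Q_7)}\longrightarrow\frac{H_{V_\eps}(a,b)^\alpha-H_{V'_\eps}(a,b)^\alpha}{H_{Q_7}(a,b)^\alpha}.
\]
By Lemma \ref{lem:tube}, all three kernels lie in a fixed compact subinterval of $(0,\infty)$. Since $\alpha>0$, the same lemma shows that the limit is at least $c\eps^2$. By uniformity, for all $k$ large enough depending on $\ell$,
\begin{equation}\label{eq:big}
Z_\delta(Q_7)\leq C\eps^{-2}\big(Z_\delta(V_\eps)-Z_\delta(V'_\eps)\big),\qquad(a,b)\in\KK_\delta .
\end{equation}
In the same way, \eqref{eq:ratio} and Lemma \ref{lem:far} give, for large $k$,
\begin{equation}\label{eq:small}
Z_{\delta'}(W_{7/\eps})-Z_{\delta'}(W_{1/\eps})\leq C\eps^2Z_{\delta'}(W_5),\qquad(u,v)\in\UU_{\delta'} .
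\end{equation}
The constants in \eqref{eq:big} and \eqref{eq:small} do not depend on $\ell$. We apply Lemma \ref{lem:count}(i), then \eqref{eq:big}, Lemma \ref{lem:repin} and \eqref{eq:small}, and obtain
\[
M_k\leq C\sum_{(u,v)\in\UU_{\delta'}}Z_{\delta'}(W_5,u,v).
\]
A polymer contributes to at most one term of this sum, because $u$ and $v$ are the unique minimizers of $x+y$ and $x-y$ among its vertices in $\{x<0\}$. It lies in $[-4,5]\times[-5,5]$ and $|u-v|>1$, so its diameter is in $[1,16)$. The proposition follows from Lemma \ref{lem:count}(ii) with mesh $\delta'$.
\end{proof}

\section{Proof of main result}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that one of the models has a conformally invariant scaling limit. By Proposition \ref{prop:ratio}, the hypothesis of Proposition \ref{prop:scales} is satisfied. Choose $\ell\geq5$ so large that $4C_12^{-(\ell-3)/2}\leq1$. Let $k_1\geq\ell$ be such that the inequality of Proposition \ref{prop:scales} holds for $k\geq k_1$, and choose $C_2$ such that $M_k\leq C_22^{k/2}$ for $k<k_1$. If this bound holds for all indices below some $k\geq k_1$, then
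\[
M_k\leq4C_1C_22^{(k-\ell+3)/2}\leq C_22^{k/2}.
\]
By induction it holds for all $k$. This contradicts the bound $M_k+M_{k+1}\geq c2^k$ of Theorem \ref{thm:weight}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unrooted}]
Suppose that $c_\delta\mu_\delta$ converges to a measure $\mu$ as in the statement. Choose a continuous, compactly supported function $\varphi\geq0$ with $\mu(\varphi)>0$, such that $\varphi(X)\geq1$ whenever $1\leq\diam X\leq4$ and $X$ lies in the closed ball of radius $5$ about the origin.

For $\delta=2^{-k}$, each class of polymers on $\delta\Z^d$ with diameter in $[1,4)$ has at least $c\delta^{-d}$ translates in this ball. By Theorem \ref{thm:weight},
\[
\mu_\delta(\varphi)\geq c(M_k+M_{k+1})\geq c2^k .
\]
Since $c_\delta\mu_\delta(\varphi)$ converges, we get $c_{2^{-k}}\leq C2^{-k}$.

Now let $\varphi_2(X)=\varphi(2X)$. Then $\mu_\delta(\varphi_2)=\mu_{2\delta}(\varphi)$, and by dilation invariance,
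\[
\frac{c_\delta}{c_{2\delta}}=\frac{c_\delta\mu_\delta(\varphi_2)}{c_{2\delta}\mu_{2\delta}(\varphi)}\longrightarrow\frac{\mu(\varphi_2)}{\mu(\varphi)}=1 .
\]
Hence $k^{-1}\log c_{2^{-k}}\to0$, which is a contradiction.
\end{proof}

\end{document}
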